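\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\av}{av}
\newcommand{\pf}{\noindent\textbf{Proof -- }}
\newcommand{\pfof}[1]{\noindent\textbf{Proof of #1 -- }}
\newcommand{\fin}{\hfill$\square$\medskip}

\title{Reflection positivity and the master field in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

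\begin{document}

\begin{abstract}
We study Wilson's lattice Yang-Mills theory on $\Z^d$, $d\geq 3$, in 't~Hooft's large $N$ limit, outside the strong coupling regime. At every coupling and in every pure phase, we prove that the Wilson loops contained in a coordinate hyperplane have variance $O(N^{-2})$. At weak coupling $\lambda$, we bound the curvature of every limiting master field in operator norm, scale by scale. We deduce that the master field obeys a perimeter law when $d\geq 5$, and that its string tension is at most $e^{-c/\sqrt\lambda}$ when $d=4$ and at most $C\lambda^2$ when $d=3$.
\end{abstract}

\maketitle

\section{Introduction}

The large $N$ limit of Yang-Mills theory \cite{tHooft} is expected to be described by a deterministic object, the master field \cite{Singer}. In two dimensions, its study began with the asymptotics of the heat kernel measure on the unitary group. These were found by P.~Biane \cite{Biane} and F.~Xu \cite{Xu}, and derived from Schur-Weyl duality by T.~L\'evy \cite{Levy08}, whose paper is our starting point. The master field has since been constructed on the plane and on closed orientable surfaces (see \cite{Levy17,DN,Dahlqvist} and the references there).

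In dimension $d\geq 3$, S.~Chatterjee \cite{Chatterjee} and J.~Jafarov \cite{Jafarov} have proved that Wilson loops on the lattice factorize and that their limit satisfies an area law. Another approach to factorization is due to H.~Shen, R.~Zhu and X.~Zhu \cite{SZZ}, and T.~Lemoine \cite{Lemoine} has treated the heat kernel action. All these results require the coupling to be strong, whereas the continuum limit is to be sought at weak coupling. Our purpose is to reach the weak coupling regime in infinite volume.

Let $G$ be $U(N)$ or $SU(N)$. A configuration assigns $U_e\in G$ to each oriented edge $e$ of $\Z^d$, with $U_{\bar e}=U_e^{-1}$ for the reversed edge $\bar e$. We denote by $U(\gamma)$ the ordered product along a path $\gamma$ and set $\tr=\frac1N\Tr$. The Gibbs states at 't~Hooft coupling $\lambda>0$ are defined by the Haar measure on the edges and a weight $w(U(\partial p))$ for each plaquette $p$, where
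$$w(g)=\exp\Big(\frac{2N}{\lambda}\re\Tr g\Big).$$
A \emph{pure phase} is a Gibbs state which is invariant and ergodic under translations. Pure phases exist, and every translation-invariant Gibbs state is a mixture of them \cite{Georgii}. Our first result holds at every coupling.

\begin{theorem}\label{thm fact}
Let $d\geq 3$ and $\lambda>0$. Let $\gamma$ be a loop contained in a coordinate hyperplane. For every $N$ and every pure phase,
$$\Var\big[\tr U(\gamma)\big]\leq \frac{C(d,\lambda,\gamma)}{N^2}.$$
In particular, $\E\prod_i\tr U(\gamma_i)=\prod_i\E\tr U(\gamma_i)+O(N^{-2})$ for every finite family of such loops.
\end{theorem}

Now choose a pure phase for each $N$. Along a subsequence, the expected normalized traces of all $R\times T$ rectangles converge. We denote the limits by $W(R,T)$. They are non-negative, and the string tension is
$$\sigma=\limsup_{R\to\infty}\;-R^{-2}\log W(R,R).$$
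Our main result is the following.

\begin{theorem}[see also Theorem \ref{thm block}]\label{thm main}
Let $d\geq 3$. There exist $\lambda_0,c,C>0$, depending only on $d$, such that the following holds for all $\lambda\leq\lambda_0$ and all choices of the phases and the subsequence.

1. If $d\geq 5$, then $W(R,T)\geq e^{-C\lambda(R+T)}$ for all $R,T\geq1$. In particular, $\sigma=0$.

2. If $d=4$, then $\sigma\leq e^{-c/\sqrt\lambda}$.

3. If $d=3$, then $\sigma\leq C\lambda^2$.
\end{theorem}

Since the area law holds at strong coupling, the master field undergoes a deconfining transition in every dimension $d\geq5$. Such a transition was observed numerically by Creutz \cite{Creutz} for $SU(2)$ in dimension five, and established for $U(1)$ in dimension four by Guth \cite{Guth} and by Fr\"ohlich and Spencer \cite{FS}. In dimensions three and four, Seiler's inequality $W(R,T)\geq W(1,1)^{RT}$ \cite{Seiler} bounds $\sigma$ only by a quantity of order $\lambda$. The order $\lambda^2$ in dimension three is the predicted one \cite{KKN}.

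Let us also say what we do not prove. In dimension four, asymptotic freedom predicts the smaller order $e^{-c/\lambda}$. We give no lower bound on $\sigma$, and we do not show that the limit is independent of the phases and the subsequence. Theorem \ref{thm fact} does not cover loops which extend in all $d$ directions, and Theorem \ref{thm main} concerns only $N=\infty$.

The proofs rest on a comparison between time evolution and Gaussian noise. In the temporal gauge, Wilson's weight between two consecutive times is the reproducing kernel of the Segal-Bargmann space. It follows that a polynomial observable varies less in one unit of time than it does when independent complex Gaussian matrices are added to its arguments. For linear observables, this is a form of the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS}, used in gauge theory by Borgs and Seiler \cite{BS}. When $N$ tends to infinity, the noise becomes a bounded operator, as in Biane's free Segal-Bargmann transform \cite{BianeSB}. The comparison then extends to analytic functions of the field, including Ba\l aban's iterated block averages \cite{Balaban}.

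In Section 2, we prove that every pure phase is reflection positive in all coordinate and diagonal hyperplanes. Section 3 contains the comparison with Gaussian noise. In Section 4, we combine it with an infrared bound to prove Theorem \ref{thm fact}. In Section 5, we pass to the limit and represent the noise by creation operators on a Fock space. In Section 6, we follow this noise through the block averages. In Section 7, we bound the curvature of the averaged fields in operator norm. Finally, in Section 8, we return to Wilson loops and prove Theorem \ref{thm main}.

\section{Positivity properties of Gibbs states}

Reflection positivity in coordinate hyperplanes is classical for periodic boundary conditions \cite{OS}. Diagonal hyperplanes appear in \cite{FILS} and are used in the numerical bootstrap of \cite{KZ}. We need all these reflections in one and the same ergodic state, which a torus does not provide. A related variational selection of states on adapted tori is used for spin systems in \cite{Qiu}.

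\subsection{The temporal gauge}

We write $x=(x_0,\ldots,x_{d-1})$, call $x_0$ the time and $\{x_0=t\}$ the layer $t$. Edges and plaquettes are spatial if they lie in a layer, and temporal otherwise. The translation by $x$ is denoted by $S^x$. A state is periodic if it is invariant under $m\Z^d$ for some $m$.

Let $H$ be a periodic sum of translates of a continuous local function, and $H_V$ its restriction to a volume $V$. The limit $p(H)=\lim|V|^{-1}\log\E[e^{H_V}]$ exists. It is the same whether $\E$ refers to a Gibbs state and $V$ is a large cube, or $\E$ refers to Wilson's measure on a large torus $V$ of fixed shape, because boundary conditions contribute only surface terms \cite{Georgii}. By Jensen's inequality, the mean of $H$ per site in any periodic Gibbs state $\mu$ satisfies
\begin{equation}\label{tangent}
\langle H\rangle_\mu\leq p(H).
\end{equation}

For an edge $e$ of $\Z^{d-1}$ from $y$ to $y'$, set
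$$X_t(e)=U\big((0,y)\to(t,y)\big)\,U_{(t,e)}\,U\big((t,y')\to(0,y')\big),$$
where arrows denote straight paths. Gibbs states are gauge invariant, so that the law of $X$ determines $\mu$. This law is a Gibbs state of the model whose weights are those of the spatial plaquettes and the factors $w(X_t(e)X_{t+1}(e)^{-1})$. Inequality (\ref{tangent}) holds in this model too.

The law of $X$ has the same periods as $\mu$. Indeed, it is invariant under time-independent gauge transformations, and a local function of $X$ with this invariance is a gauge-invariant local function of $U$ which does not depend on the choice of the reference layer.

Let $\Lambda$ be a finite set of positively oriented edges of $\Z^{d-1}$. Let $K$ be the operator on $L^2(G^\Lambda)$ with kernel
$$\kappa(\xi,\zeta)=\prod_{e\in\Lambda}w(\xi_e\zeta_e^{-1}).$$
Every irreducible representation of $G$ occurs in a tensor power of $\C^N\oplus\overline{\C^N}$, so that all character coefficients of $w$ are strictly positive. Hence $K$ is positive, and $K^{1/2}$ is a bijection of the space of polynomials in the matrix entries and their conjugates.

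\begin{lemma}\label{two layers}
Let $\mu$ be a periodic Gibbs state. Let $\xi$ and $\zeta$ be the restrictions of $X_t$ and $X_{t+1}$ to $\Lambda$. Then $(\xi,\zeta)$ and $(\zeta,\xi)$ have the same law. Moreover, $\E[J(\xi,\zeta)/\kappa(\xi,\zeta)]\geq0$ for every continuous positive semidefinite kernel $J$.
\end{lemma}

\pf Let $b$ be a real polynomial kernel whose symmetric part is negative semidefinite. The operator $A=K^{-1/2}bK^{-1/2}$ has finite rank, and $\|1+\eps A\|^2\leq1+\eps^2\|A\|^2$ for $\eps>0$. Choose a period $m$ of $\mu$ larger than the diameter of $\Lambda$. For small $\eps$, let $H$ be the sum of the translates by $m\Z^d$ of $\log(1+\eps b/\kappa)(\xi,\zeta)$.

On a torus of side $M\in m\Z$, the partition function is $\Tr\mathbf T^M$, with $\mathbf T=\mathbf K^{1/2}\mathbf V\mathbf K^{1/2}\geq0$. Here $\mathbf K$ is the analogue of $K$ for a whole layer and $\mathbf V$ is the multiplication by the spatial weights. Inserting $e^H$ replaces this trace by $\Tr(B_1\mathbf T\cdots B_M\mathbf T)$, where the $B_s$ are tensor products containing altogether $(M/m)^d$ factors $1+\eps A$. H\"older's inequality for Schatten norms gives $p(H)\leq m^{-d}\eps^2\|A\|^2$. Letting $\eps$ tend to $0$ in (\ref{tangent}), we find $\E[b/\kappa]\leq0$.

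Taking $b$ antisymmetric, with both signs, proves the first assertion by the Stone-Weierstrass theorem. Taking $b=-f\otimes f$ proves the second, by density and Mercer's theorem. \fin

\begin{lemma}\label{period two}
Every periodic Gibbs state is invariant under $2\Z^d$.
\end{lemma}

\pf We claim that a Gibbs state in the temporal gauge is determined by its marginal on two consecutive layers. Suppose that its marginal on the layers $s,\ldots,t$ is known, with $s<t$. Let $\xi,\zeta$ be as above, and let $\eta$ denote the variables of these layers other than $\xi$. The conditional density of $\xi$ given all other variables is proportional to $h(\xi,\eta)\kappa(\xi,\zeta)$, for an explicit positive continuous local function $h$. For $F$ continuous and local and $\varphi$ polynomial,
$$\E\left[\frac{F(\xi,\eta)\,(K\varphi)(\zeta)}{\kappa(\xi,\zeta)}\right]=\E\left[\frac{\varphi(\xi)}{h(\xi,\eta)}\int F(\xi',\eta)h(\xi',\eta)\,d\xi'\right],$$
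as one sees by integrating out $\xi$ on both sides. The right-hand side is known, and the integrands on the left span a dense set of continuous functions of $(\xi,\eta,\zeta)$. As $\Lambda$ is arbitrary, the marginal on the layers $s,\ldots,t+1$ is known. The same argument applies backwards in time, and the claim follows.

By Lemma \ref{two layers}, a periodic Gibbs state is therefore invariant under all reflections $x_0\mapsto2t+1-x_0$, hence under the translation by $2e_0$. Any coordinate can serve as the time. \fin

\subsection{Reflection positivity}

A \emph{mirror} is a hyperplane $\{x_i=a\}$ with $a\in\frac12\Z$, or $\{x_i\pm x_j=a\}$ with $i\neq j$ and $a\in\Z$. To treat all mirrors alike, we cut each edge at its midpoint and write $U_e$ as the product of two half-edge variables, the first of which is an independent Haar variable. A local function is supported on one side of a mirror if it depends only on half-edges of one closed half-space.

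\begin{proposition}\label{RP}
Let $\mu$ be a pure phase and $\theta$ the reflection in a mirror. Then $\mu$ is invariant under $\theta$, and $\E[v\,\overline{\theta v}]\geq0$ for every continuous local function $v$ supported on one side of the mirror.
\end{proposition}

\pf We may assume that the mirror is $\{x\cdot\alpha=0\}$ with $\alpha=e_i$ or $e_i\pm e_j$, or $\{x\cdot\alpha=\frac12\}$ with $\alpha=e_i$. Let $v$ be real and set $O=v\,\theta v$. Take $r$ large compared with the support of $O$, take $m>2r+2$ odd, and set
$$H=-\sum_{x:\ \mathrm{dist}(x\cdot\alpha,\,m\Z)>r}S^xO.$$
This sum is invariant under $\theta$. For $M\in m\Z$, consider the torus whose periods are generated by $2M\alpha/|\alpha|^2$ and $M(\alpha^\perp\cap\Z^d)$. The fixed set of $\theta$ consists of two parallel mirrors, which cut the torus into two halves. No term of $H$ meets them. A plaquette cut by one of them has weight $w(A\,(\theta A)^{-1})$, where $A$ is the holonomy along one half of its boundary. Products of such weights are positive semidefinite kernels. Conditioning on the edges which lie in the mirrors, we see that $\E[O]\geq0$ under Wilson's measure on this torus tilted by $e^{\eps H}$.

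Let $M\to\infty$ and then $\eps\downarrow0$ along subsequences. The limit $\mu'$ is a Gibbs state, invariant under $m\Z^d$, with $\E_{\mu'}[O]\geq0$. Since $m$ is odd, Lemma \ref{period two} shows that $\mu'$ is translation invariant. By convexity and (\ref{tangent}), the mean of $H$ per site in the tilted state is at least $p(\eps H)/\eps\geq\langle H\rangle_\mu$. Hence $\langle H\rangle_{\mu'}\geq\langle H\rangle_\mu$, that is, $\E_\mu[O]\geq\E_{\mu'}[O]\geq0$.

Now let $f$ be real, continuous and local. Take for $v$ the average of the translates of $f-a$ over a large cube on one side of the mirror. The ergodic theorem gives $(\E f-a)(\E\theta f-a)\geq0$ for all real $a$, so that $\E f=\E\theta f$. The case of complex $v$ follows. \fin

In particular, pure phases are invariant under all symmetries of the lattice.

\section{Time evolution and Gaussian noise}

Let $(Z_e)$ be independent $N\times N$ matrices indexed by the oriented edges of $\Z^{d-1}$, whose entries are independent standard complex Gaussian variables divided by $\sqrt N$. The matrices $Z_e$ and $Z_{\bar e}$ are independent, and $Z$ is independent of $X$. Set $\tilde X_t(e)=X_t(e)+\sqrt\lambda\,Z_e$. In this section, a polynomial in $X_t$ is a polynomial in the entries of the matrices $X_t(e)$, both orientations being allowed, without complex conjugation.

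\begin{proposition}\label{SB}
In a pure phase, every polynomial $P$ in two layers satisfies
\begin{equation}\label{eq SB}
-\re\E\left[P(X_0,X_1)\overline{P(X_1,X_0)}\right]\leq\E\big|P(X_0,\tilde X_1)-P(X_0,X_1)\big|^2.
\end{equation}
\end{proposition}

\pf Choose $\Lambda$ containing the edges involved. Regard a configuration on $\Lambda$ as a real vector, by taking the real and imaginary parts of the entries. Then $\kappa(x,y)=e^{x\cdot y/s}$ with $s=\lambda/2N$. Let $z$ be a vector of independent rotation-invariant complex Gaussian variables of variance $s$. For real $x,y$ and polynomials $F,F'$,
$$\E\left[F(z)e^{x\cdot z/s}\;\overline{F'(z)e^{y\cdot z/s}}\right]=e^{x\cdot y/s}\,\E\left[F(y+z)\overline{F'(x+z)}\right],$$
as one checks on exponential generating functions. Thus the kernel
$$J(x,y)=\kappa(x,y)\,\E\big[P(x,y+z)\overline{P(y,x+z)}\big]$$
is the Gram kernel of the random variables $P(x,z)e^{x\cdot z/s}$. Adding $z$ to the real coordinates adds $z_1+iz_2$ to a matrix entry and $z_1-iz_2$ to its conjugate. These two variables are independent, with variance $\lambda/N$. Lemma \ref{two layers} therefore gives
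$$\E\big[P(X_0,\tilde X_1)\overline{P(X_1,\tilde X_0)}\big]\geq0.$$
Write $P(X_0,\tilde X_1)=P(X_0,X_1)+n$ and $P(X_1,\tilde X_0)=P(X_1,X_0)+n'$. The variables $n$ and $n'$ have mean zero given $X$, and they have the same $L^2$ norm by Lemma \ref{two layers}. The result follows from the Cauchy-Schwarz inequality. \fin

The right-hand side of (\ref{eq SB}) is computed by a sum over permutations, which we sort by powers of $N$ as in \cite{Levy08}.

\begin{lemma}\label{wick}
Let $k\geq1$ and let $A_i,B_i$ be deterministic unitary matrices. Set $A=A_0Z_{e_1}A_1\cdots Z_{e_k}A_k$ and $B=B_0Z_{f_1}B_1\cdots Z_{f_k}B_k$. Then
$$\big|\E[\tr A\;\overline{\tr B}]\big|\leq\frac{k!}{N^2},\qquad\Big|\E[\tr AB^*]-\prod_{i=1}^k\delta_{e_if_i}\prod_{i=0}^k\tr(A_iB_i^*)\Big|\leq\frac{k!}{N}.$$
Both expectations vanish if $A$ and $B$ contain different numbers of Gaussian factors.
\end{lemma}

\pf The last assertion follows from the invariance of $Z$ under multiplication by a phase. Wick's formula expresses each expectation as a sum over the permutations $\pi$ such that $f_{\pi(i)}=e_i$. Each term is $N^{-k}$ times the normalization of the traces, times a product of non-normalized traces of words in which the letters $A_i$ and $B_j^*$ alternate. In the first expectation, $A_kA_0$ and $B_kB_0$ count as single letters, and there are at most $k$ traces. In the second, there are at most $k+1$. Equality forces each trace to have two letters. As $A_0$ is next to $B_0^*$, this implies successively $\pi(1)=1$, $\pi(2)=2$, and so on. \fin

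\section{The factorization property}

Proposition \ref{SB} controls the variation of a Wilson loop in time. To control its variance, we use an infrared bound valid for all local observables. The idea of combining coordinate and diagonal reflections in Fourier space comes from the sliding-scale infrared bound of Aizenman and Duminil-Copin \cite{ADC}. We set $D(s)=|1-e^{is}|^2$. In this section, norms are those of $L^2(\mu)$.

\begin{proposition}\label{IR}
Let $\mu$ be a pure phase. Let $f$ be a centred continuous function of the edges within distance $r$ of the origin. Its spectral measure $\rho$ under the translations satisfies
$$\rho(dp)\leq C(d,r)\,\|f\|^2\,\frac{dp}{\sum_iD(p_i)}.$$
\end{proposition}

We first draw the consequence that we need.

\medskip
\pfof{Theorem \ref{thm fact}} We may assume that $\gamma$ lies in the layer $0$. Set $f=\tr U(\gamma)-\E\tr U(\gamma)$. As $d\geq3$, the function $1/\sum_iD(p_i)$ is integrable. Hence $\rho(|p_0|\leq\eta)\leq\frac12\|f\|^2$ for some $\eta=\eta(d,\gamma)>0$, so that $\|f\|^2\leq C(d,\gamma)\|f-S^{e_0}f\|^2$. Let $m$ be the length of $\gamma$. Applying (\ref{eq SB}) to $P=\tr X_0(\gamma)-\tr X_1(\gamma)$, and then Lemma \ref{wick}, we find
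$$\|f-S^{e_0}f\|^2\leq\frac1{N^2}\sum_{k=1}^m\lambda^k\,k!\binom mk^2.$$
This proves the bound on the variance. Normalized traces are bounded by $1$, so that their products also have variance $O(N^{-2})$. The last assertion follows by induction on the number of loops. \fin

The proof of Proposition \ref{IR} starts with a single family of parallel mirrors.

\begin{lemma}\label{one mirror}
Let $\alpha=e_i$ or $e_i\pm e_j$. Let $v$ be a continuous local function supported within distance $r$ of $\alpha^\perp$, and set $g=(1-S^\alpha)v$. The spectral measure of $g$ under $S^\alpha$ has a density bounded by $C(r)\|g\|^2$.
\end{lemma}

\pf Write $S=S^\alpha$ and let $\theta$ be the reflection in $\alpha^\perp$. Each $S^l\theta$ is the reflection in a mirror at distance $|l\alpha|/2$ from $\alpha^\perp$. Suppose that $h$ is supported within distance $r+2$ of $\alpha^\perp$ and is odd under $\theta$ or under $S\theta$. By Proposition \ref{RP}, $\langle h,S^lh\rangle\leq0$ for $|l|\geq2r+6$. The Fej\'er sums of this positive definite sequence are non-negative. Hence $\sum_l|\langle h,S^lh\rangle|\leq C\|h\|^2$, and $h$ has a spectral density bounded by $C\|h\|^2$.

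Write $v=v_++v_-$ with $\theta v_\pm=\pm v_\pm$, and set $g_\pm=(1-S)v_\pm$. Then $S\theta g_\pm=\mp g_\pm$. In particular, $g_+$ and $g_-$ are orthogonal, and the previous paragraph applies to $g_+$. It also applies to $v_-$. Thus at most half of the spectral mass of $v_-$ lies in a fixed small neighbourhood of $0$, and $\|v_-\|^2\leq C\|g_-\|^2$. The spectral density of $g_-$ is therefore at most $C\|g_-\|^2$. \fin

\pfof{Proposition \ref{IR}} Let $M_i$ be the operation of averaging a measure over the translations of the variable $p_i$. We apply Lemma \ref{one mirror} to all finite linear combinations of translates of $f$ by vectors of $\alpha^\perp\cap\Z^d$. By density of trigonometric polynomials, we obtain the following statement. Under the measure $D(p\cdot\alpha)\rho$, the conditional law of $p\cdot\alpha$, given the restriction of the character $p$ to $\alpha^\perp\cap\Z^d$, has a density bounded by $C$.

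For $\alpha=e_i$, this reads
\begin{equation}\label{axis}
D(p_i)\rho\leq CM_i\big(D(p_i)\rho\big).
\end{equation}
For $\alpha=e_i\pm e_j$, we are conditioning on $p_i\mp p_j$ and on the other coordinates. Hence $2p_j$, and therefore $p_j$, has a bounded conditional density given the coordinates other than $p_i$ and $p_j$. In other words,
\begin{equation}\label{diag}
M_i\big(D(p_i\pm p_j)\rho\big)\leq CM_iM_j\big(D(p_i\pm p_j)\rho\big).
\end{equation}
By (\ref{axis}), a fixed small neighbourhood of $\{p_i=\pi\}$ contributes at most one half of $M_i(D(p_i)\rho)$. Outside this neighbourhood,
$$D(p_i)\leq CD(2p_i)\leq 2C\big(D(p_i+p_j)+D(p_i-p_j)\big).$$
Since $D(p_i\pm p_j)\leq2D(p_i)+2D(p_j)$, it follows from (\ref{diag}) that
$$M_i\big(D(p_i)\rho\big)\leq CM_iM_j\big((D(p_i)+D(p_j))\rho\big).$$
Starting from (\ref{axis}) and adding one coordinate at a time, we bound $D(p_i)\rho$ by $CM_0\cdots M_{d-1}(\sum_jD(p_j)\rho)\leq C\|f\|^2dp$. Finally, $\rho(\{0\})=0$ by ergodicity. \fin

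\section{The master field and its Fock space}

From now on, $c$ and $C$ denote positive constants which depend only on $d$.

\subsection{Master fields}

Consider the $*$-algebra freely generated by unitaries $u_e$ indexed by the oriented edges of $\Z^d$, with $u_{\bar e}=u_e^*$. A configuration $U$ defines a tracial state on this algebra by evaluation. The tracial states form a compact metrizable space for pointwise convergence.

\begin{definition}
A \emph{master field} is a random tracial state $\tau$ which is the limit in law, along a sequence $N\to\infty$, of the tracial states defined by pure phases at coupling $\lambda$.
\end{definition}

We fix a master field. By Theorem \ref{thm fact}, the value of $\tau$ on a loop contained in a layer is deterministic. We write $\|a\|_2=\tau(a^*a)^{1/2}$, which is a priori random, and
$$\langle a,b\rangle=\E\,\tau(a^*b),\qquad\|a\|_\E=\langle a,a\rangle^{1/2}.$$
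The operator norm of $a$ on $L^2(\tau)$ is $\lim_m\tau((a^*a)^m)^{1/2m}$. Its essential supremum is a $C^*$-seminorm, and we denote by $\cC$ the corresponding $C^*$-algebra. An element of $\cC$ is supported in a set if it is a limit of polynomials in the edges of this set. The symmetries of the lattice act on $\cC$ and preserve $\langle\cdot,\cdot\rangle$. Proposition \ref{RP}, applied to matrix entries, gives
\begin{equation}\label{RP limit}
\langle a,\theta a\rangle\geq0\quad\text{if $a$ is supported on one side of the mirror of $\theta$.}
\end{equation}
We keep the notation $X_t(e)$ for the words which define the temporal gauge.

\subsection{Creation operators}

Fix a value of $\tau$. Let $\cM$ be the $C^*$-algebra generated by the $u_e$ acting on $L^2(\tau)$. We use a standard construction of free probability \cite{VDN,Shlyakhtenko}. The algebra $\cM$ acts on the first tensor factor of each summand of
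$$\mathcal F=\bigoplus_{k\geq0}\ \bigoplus_{e_1,\ldots,e_k}L^2(\tau)^{\otimes(k+1)},$$
where the $e_i$ are oriented edges of $\Z^{d-1}$. The operator $\ell_e$ sends a vector $\xi$ of the summand $(e_1,\ldots,e_k)$ to the vector $1\otimes\xi$ of the summand $(e,e_1,\ldots,e_k)$. Thus $\ell_e^*a\ell_f=\delta_{ef}\tau(a)$. Let $\Omega$ be the vector $1$ of the summand $k=0$.

For an operator $n$ on $\mathcal F$, set
$$|n|=\sup\{\|an\|:a\in\cM,\ \|a\|_2\leq1\}.$$
We have $\|n\|\leq|n|$ and $|\ell_e|=1$. Moreover, $|anb|\leq\|a\|\,|n|\,\|b\|$ for $a\in\cM$ and $b$ bounded. For a set $\Lambda$ of edges, let $\cN(\Lambda)$ be the closure, for this norm, of the span of the products $a_0\ell_{e_1}a_1\cdots\ell_{e_k}a_k$ with $k\geq1$, $a_i\in\cM$ and $e_i\in\Lambda$. If $n_i\in\cN(\Lambda_i)$ and the sets $\Lambda_i$ are disjoint, then the operators $an_i$ have orthogonal ranges. Hence
\begin{equation}\label{orth}
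\Big|\sum_in_i\Big|^2\leq\sum_i|n_i|^2.
\end{equation}
We write $\cN$ when all edges are allowed. Then $\cB=\cM\oplus\cN$ is a Banach algebra for the norm $\|a\|+|n|$, and $\cN$ is an ideal of $\cB$. Let $\cA$ be the closed unital subalgebra of $\cB$ generated by the elements $X_0(e)$ and $X_1(e)+\sqrt\lambda\,\ell_e$.

\begin{proposition}\label{free SB}
Almost surely, the exchange of $X_0$ and $X_1$ defines a trace-preserving automorphism $\iota$ of the $C^*$-algebra which they generate, and the following holds. Let $a+n\in\cA$, with $a\in\cM$ and $n\in\cN$. Assume that $\iota a=-h^*ah'$ for unitaries $h,h'\in\cM$ within distance $\frac14$ of $1$. Then
$$\|a\|_2\leq\sqrt2\,\|n\Omega\|.$$
\end{proposition}

\pf Let $Q$ be a word in the two layers. By (\ref{eq SB}) and Lemma \ref{wick}, $\tr Q(X_0,X_1)-\tr Q(X_1,X_0)$ tends to $0$ in $L^2$. This proves the first assertion.

Let $P$ be a non-commutative polynomial in the two layers. Let $\chi$ be a polynomial in normalized traces of words in the two layers which is real on unitary configurations. We apply (\ref{eq SB}) to the entries of $\chi P$, sum, and divide by $N$. Exchanging the layers, or adding the noise, changes $\chi$ by a quantity which tends to $0$ in $L^2$. It tends to $0$ in every $L^q$ with $q<\infty$, because the operator norms of the $Z_e$ have moments bounded uniformly in $N$. The second estimate of Lemma \ref{wick} now gives $\E[\chi^2\Delta]\geq0$ in the limit, where
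$$\Delta=\big\|\big(P(X_0,X_1+\sqrt\lambda\,\ell)-P(X_0,X_1)\big)\Omega\big\|^2+\re\tau\big(P(X_1,X_0)^*P(X_0,X_1)\big).$$
This is a continuous function of the traces of words in the two layers, so that $\Delta\geq0$ almost surely by the Stone-Weierstrass theorem. By separability and continuity, we have almost surely $-\re\tau((\iota a)^*a)\leq\|n\Omega\|^2$ for all $a+n\in\cA$. Under the assumption of the proposition, $\|a+\iota a\|_2\leq\frac12\|a\|_2$, and the left-hand side is at least $\frac12\|a\|_2^2$. \fin

\subsection{From moments to operator norms}

We shall apply Proposition \ref{free SB} to all odd powers of an observable. For $Y\in\cM$ self-adjoint and $\nu>0$, set
$$\Sigma_m(Y,\nu)=\sum_{l\geq1}\nu^l\sum_{j_0+\cdots+j_l=m-l}\|Y^{j_0}\|_2\cdots\|Y^{j_l}\|_2.$$
If $|n|\leq\nu$, then $\|Y^jn\|\leq\nu\|Y^j\|_2$. Expanding the power, we find
\begin{equation}\label{powers}
\big\|\big((Y+n)^m-Y^m\big)\Omega\big\|\leq\Sigma_m(Y,\nu).
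\end{equation}

\begin{lemma}\label{catalan}
Let $L\geq1$. If $\|Y^m\|_2\leq L\,\Sigma_m(Y,\nu)$ for every odd $m$, then $\|Y\|\leq50L\nu$.
\end{lemma}

\pf Assume the contrary and set $s=2/\|Y\|$, so that $L\nu s\leq\frac1{25}$. Set $F_M=\sum_{j\leq M}\|Y^j\|_2s^j$. Each term of positive even index is at most twice the previous one. Hence
$$F_M\leq1+3L\sum_{l\geq1}(\nu s)^lF_{M-1}^{l+1}.$$
By induction, $F_M\leq2$ for all $M$. This contradicts the fact that $\|Y^j\|_2^{1/j}$ tends to $\|Y\|$. \fin

Here is a first application. Let $Y$ be the real or imaginary part of $X_0(e)-X_1(e)$. Then $\iota Y=-Y$, and $Y+n\in\cA$ for some $n$ with $|n|\leq\sqrt\lambda$. Proposition \ref{free SB}, inequality (\ref{powers}) and Lemma \ref{catalan} give $\|Y\|\leq C\sqrt\lambda$. By symmetry, every plaquette $p$ satisfies
\begin{equation}\label{plaquette}
\|u(\partial p)-1\|\leq C\sqrt\lambda.
\end{equation}
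At weak coupling, the spectrum of a plaquette thus has a gap, as in the two-dimensional model of Gross and Witten \cite{GW}.

\section{Block averages}

\subsection{Definition}

A field with values in a Banach algebra is a family of invertible elements $v_e$ with $v_{\bar e}=v_e^{-1}$. We use a variant of the averaging operation of \cite{Balaban}, which doubles the mesh in space and leaves the time unchanged.

Let $z\in\{-1,0,1\}^{d-1}$ have independent coordinates with law $(\frac14,\frac12,\frac14)$. Let $\gamma$ be a uniformly chosen shortest path from $0$ to $z$. We denote by $\av$ the average over $z$ and $\gamma$. For an edge $E$ from $(t,y)$ to $(t',y')$, let $E^0$ be the straight path from $(t,2y)$ to $(t',2y')$. Let $E^\gamma$ be the path with the same ends which follows a translate of $\gamma$, then $E^0+z$, then a translate of $\gamma$ backwards. The averaged field is
\begin{equation}\label{block}
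v'_E=\exp\Big(\av\log\big(v(E^\gamma)v(E^0)^{-1}\big)\Big)\,v(E^0).
\end{equation}
It is defined by power series whenever the arguments of the logarithms are conjugate to elements within $\frac12$ of $1$. This operation is compatible with the reversal of edges and preserves unitarity. It commutes with gauge transformations, with translations and reflections of time, and with the symmetries of $2\Z^{d-1}$.

Starting from $u^{(0)}=u$, we obtain unitary fields $u^{(k)}$ with values in $\cC$, as long as (\ref{block}) is defined. We draw the edges of level $k$ on $\Z\times2^k\Z^{d-1}$. Each $u^{(k)}_E$ is a limit of linear combinations of holonomies of paths which have the same ends as $E$, stay in the same layers, and stay within spatial $\ell^\infty$ distance $2^k-1$ of $E$.

Let $\delta_k$ and $\eps_k$ be the values of $\|u^{(k)}(\partial p)-1\|$ for spatial and temporal plaquettes of level $k$, respectively. For a temporal edge $E$, the loops in (\ref{block}) bound strips of temporal plaquettes, so that
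\begin{equation}\label{temporal}
\|u^{(k+1)}_E-u^{(k)}(E^0)\|\leq C\eps_k.
\end{equation}
For spatial edges, the same holds with $\delta_k$ in place of $\eps_k$. In particular, $\eps_{k+1}\leq C(\delta_k+\eps_k)$.

Consider, at level $k$ and in the layer $0$, the square $[-1,1]\times[0,2]$ of the plane $(x_1,x_2)$. Let $\Gamma^\gamma$ be the loop which follows $\gamma$ from the origin, runs around the translate of this square by $z$, and returns along $\gamma$. Set
\begin{equation}\label{def Y}
Y_k=\frac1{2i}\av\big(u^{(k)}(\Gamma^\gamma)-u^{(k)}(\Gamma^\gamma)^{-1}\big).
\end{equation}

\begin{lemma}\label{linear}
The element $Y_k$ is self-adjoint and odd under the reflection $x_1\mapsto-x_1$. If $\delta_k+\eps_k\leq c$, then $\delta_{k+1}\leq\|Y_k\|+C\delta_k^2$.
\end{lemma}

\pf The reflection preserves the law of $\gamma$ and reverses the orientation of the square. For the second assertion, choose an axial gauge in a bounded spatial box, so that $u^{(k)}_e=e^{A_e}$ with $\|A_e\|\leq C\delta_k$. Up to $O(\delta_k^2)$, the element $u^{(k+1)}_E-1$ is the average of the sum of $A$ along $E^\gamma$. Around a plaquette, the contributions of the translates of $\gamma$ cancel. What remains is the average circulation of $A$ around the squares translated by $z$. This is a translate of $iY_k$, up to $O(\delta_k^2)$. \fin

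\subsection{Propagation of the noise}

The natural size of the curvature at the scale $2^k$ is
$$g_k=\sqrt\lambda\;2^{k(4-d)/2}.$$
In this subsection, we fix $\tau$, restrict all fields to the layers $0$ and $1$, and use the temporal gauge. Thus $u^{(0)}$ is equal to $X_0$ and $X_1$ on the two layers and to $1$ on the temporal edges. This does not change the holonomy of a path with both ends in the layer $0$. The automorphism $\iota$ acts on each $u^{(k)}$ by reflection of time.

Let $\tilde u^{(0)}$ be obtained from $u^{(0)}$ by adding $\sqrt\lambda\,\ell_e$ to each positively oriented edge $e$ of the layer $1$, and taking inverses on the reversed edges. For small $\lambda$, these inverses belong to $\cA$, because $(X_1(\bar e)+\sqrt\lambda\,\ell_{\bar e})(X_1(e)+\sqrt\lambda\,\ell_e)$ is close to $1$. Let $\tilde u^{(k)}$ be the iterated averages of $\tilde u^{(0)}$. For an edge $e$ of level $k$, let $\Lambda_e$ be the set of edges of $\Z^{d-1}$ within $\ell^\infty$ distance $2^k$ of its spatial projection.

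\begin{proposition}\label{noise}
There exist $c_1,C_1>0$, depending only on $d$, with the following property. Assume that $\sqrt\lambda+\sum_{j<k}(\delta_j+\eps_j+g_j)\leq c_1$. Then, almost surely, $\tilde u^{(k)}$ is defined and takes its values in $\cA$. Moreover, a gauge transformation with values in $\cB$, equal to $1$ on the layer $0$, turns its positively oriented edges into $(1+n^{(k)}_e)u^{(k)}_e$, where
$$n^{(k)}_e\in\cN(\Lambda_e),\qquad|n^{(k)}_e|\leq\nu_k:=C_12^{-k/2}g_k,$$
and $n^{(k)}_e=0$ in the layer $0$.
\end{proposition}

\pf We argue by induction. For $k=0$, we have $|n^{(0)}_e|\leq\sqrt\lambda$. Let us examine the passage from the level $j$ to the level $j+1$. We write $u=u^{(j)}$, $n=n^{(j)}$, $v_e=(1+n_e)u_e$ and $\eta=\delta_j+\eps_j+\nu_j$. By gauge covariance, it suffices to average $v$. The loops in (\ref{block}) are within $C\eta$ of $1$ for $v$. Hence the series converge for $\tilde u^{(j)}$ too, and their sums lie in $\cA$.

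For a path $\Gamma$, let $n(\Gamma)$ be the term of first order in $n$ of $v(\Gamma)u(\Gamma)^{-1}$. It is a signed sum of unitary conjugates of the $n_e$ along $\Gamma$. We claim that
\begin{equation}\label{first order}
v'_E(u'_E)^{-1}=1+\av n(E^\gamma)+O(\eta\nu_j),
\end{equation}
where the error lies in $\cN(\Lambda_E)$. Indeed, we may choose a unitary gauge in which $\|u_e-1\|\leq C\eta$ near $E$. The left-hand side minus $1$ is a convergent non-commutative power series in the $u_e-1$ and the $n_e$, with coefficients depending only on $d$. Each monomial contains some $n_e$. The linear part is the average of the signed sum of the $n_e$ along $E^\gamma$, which differs from $\av n(E^\gamma)$ by $O(\eta\nu_j)$.

For a vertex $y$ of level $j+1$, let $s_y$ be the average of $n(\gamma+y)$. It vanishes in the layer $0$. If $E$ goes from $y$ to $y'$, the first and last parts of $E^\gamma$ contribute $s_y-u'_Es_{y'}(u'_E)^{-1}+O(\eta\nu_j)$ to (\ref{first order}). We remove them by setting
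$$(1+n^{(j+1)}_E)\,u'_E=(1+s_y)^{-1}\,v'_E\,(1+s_{y'}).$$
We obtain
\begin{equation}\label{recursion}
n^{(j+1)}_E=\sum_eq(E,e)\,T_{E,e}\,n^{(j)}_e+r^{(j+1)}_E,\qquad|r^{(j+1)}_E|\leq C(\delta_j+\eps_j+\nu_j)\nu_j,
\end{equation}
with $r^{(j+1)}_E\in\cN(\Lambda_E)$. Here $q(E,e)$ is the probability that $e$ belongs to $E^0+z$, and $T_{E,e}$ is an average of conjugations by unitaries of $\cM$. Such a map is a contraction of each $\cN(\Lambda)$.

The rows of $q$ have sums at most $2$. Since $z$ is uniform modulo $2$, its columns have sums at most $2^{2-d}$. By Schur's test, the norm of $q$ on $\ell^2$ is at most $2^{(3-d)/2}$. The rows of $q^m$ have therefore $\ell^2$ norm at most $2^{m(3-d)/2}$.

We now iterate (\ref{recursion}), with $r^{(0)}=n^{(0)}$. At each level, the sets $\Lambda_e$ can be split into a bounded number of families of pairwise disjoint sets. Hence (\ref{orth}) gives
$$|n^{(k)}_E|\leq C\sum_{j=0}^k2^{(k-j)(3-d)/2}\sup_e|r^{(j)}_e|\leq C'\,2^{-k/2}g_k\Big(1+C_1\sum_{j<k}(\delta_j+\eps_j+\nu_j)\Big),$$
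where $C'\geq1$ depends only on $d$. We take $C_1=2C'$, and then $c_1$ so small that the last bracket is at most $2$ and the series above converge. \fin

Let $\Gamma$ be a path of level $k$ with both ends in the layer $0$. The gauge transformation does not affect its holonomy. Hence, if the length of $\Gamma$ is bounded in terms of $d$,
\begin{equation}\label{path noise}
\tilde u^{(k)}(\Gamma)=u^{(k)}(\Gamma)+n\in\cA,\qquad|n|\leq C\nu_k.
\end{equation}
If $\Gamma$ is self-avoiding of length $m\leq1/\nu_k$, we apply (\ref{orth}) to the terms of first order and obtain the same statement with
\begin{equation}\label{long path}
|n|\leq C\big(\sqrt m\,\nu_k+m^2\nu_k^2\big).
\end{equation}

\section{The curvature of the master field}

The main result of this section says that the averaged curvature is bounded, in operator norm, by the size predicted by dimensional analysis.

\begin{theorem}\label{thm block}
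There exist $c_0,C_0>0$, depending only on $d\geq3$, such that the following holds for every master field. If $g_0+\cdots+g_k\leq c_0$, then $u^{(k)}$ is defined, Proposition \ref{noise} applies at the level $k$, and
$$\delta_k\leq C_0\,g_k,\qquad\eps_k\leq C_0\,2^{-k/2}g_k.$$
\end{theorem}

The noise controls variations in time. To control $Y_k$ itself, we use the diagonal mirrors: an observable which is odd under a spatial reflection cannot be nearly constant in time. Let $\theta_0$ and $\theta_1$ be the changes of sign of $x_0$ and $x_1$, and let $\theta$ be the exchange of these two coordinates.

\begin{lemma}\label{wedge}
Let $F\in\cC$ be supported in $\{x_0\geq|x_1|\}$, with $\theta_1F=-F$. Then $\|F\|_\E\leq\|F-\theta_0F\|_\E$.
\end{lemma}

\pf Set $F'=\theta_0F$ and $s=\langle F,\theta F\rangle$. Both $F$ and $F'$ are odd under $\theta_1$, and $\theta\theta_0=\theta_1\theta$. Hence $\langle F,\theta F'\rangle=-s$ and $\langle F',\theta F'\rangle=s$. It follows that
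$$4s=\langle F-F',\theta(F-F')\rangle\leq\|F-F'\|_\E^2.$$
The element $F-\theta F'$ is supported in $\{x_0\geq x_1\}$. For this element, (\ref{RP limit}) reads $\langle F,F'\rangle\leq s$. Thus
$$\|F\|_\E^2=\tfrac12\|F-F'\|_\E^2+\langle F,F'\rangle\leq\tfrac34\|F-F'\|_\E^2.$$
\fin

Let $h_j\in\cC$ denote the value of $u^{(j)}$ on the temporal edge from $0$ to $e_0$. For $f\in\cC$, let $f_t$ denote its translate by $te_0$.

\begin{lemma}\label{poincare}
Assume that $\sum_{j<k}2^{j/2}\eps_j\leq c$. Let $f\in\cC$ be supported in $\{x_0=0,\ |x_1|\leq3\cdot2^k\}$, with $\theta_1f=-f$. Then
$$\|f\|_\E\leq C\,2^{k/2}\,\|h_kf_1h_k^*-f\|_\E.$$
\end{lemma}

\pf We first use the argument by which Hilbert spaces have Markov type $2$ \cite{Ball}. Fix $j\leq k$. Let $H_t$ be the holonomy of $u^{(j)}$ from $0$ to $te_0$, and set $a_t=H_tf_tH_t^*$. The number $\langle\theta_0a_s,a_t\rangle$ depends only on $s+t$. By (\ref{RP limit}) and Hamburger's theorem, the bounded sequence $\langle f,a_t\rangle$ is the sequence of moments of a positive measure on $[-1,1]$. Since $1-x^t\leq t(1-x)$ on this interval,
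\begin{equation}\label{markov}
\|a_t-f\|_\E\leq\sqrt t\,\|h_jf_1h_j^*-f\|_\E.
\end{equation}

Set $T=2^{k+2}-1$. Let $H$ be the product of temporal edges from $0$ to $Te_0$ in which we use the level $j$ between the times $2^j-1$ and $2^{j+1}-1$ for $j<k$, and the level $k$ afterwards. Each factor is invariant under $\theta_1$ and supported in $\{x_0\geq|x_1|\}$. Hence Lemma \ref{wedge} applies to $F=Hf_TH^*$. Since $\theta_0f=f$, it gives $\|f\|_\E\leq2\|F-f\|_\E$. We apply (\ref{markov}) to each interval of time, and then (\ref{temporal}):
\begin{align*}
\|f\|_\E&\leq4\sum_{j\leq k}2^{j/2}\|h_jf_1h_j^*-f\|_\E\\
&\leq C\,2^{k/2}\|h_kf_1h_k^*-f\|_\E+C\|f\|_\E\sum_{j\leq i<k}2^{j/2}\eps_i.
\end{align*}
The last term is at most $\frac12\|f\|_\E$ if $c$ is small enough. \fin

\pfof{Theorem \ref{thm block}} We prove the bounds in the order $\delta_0,\eps_0,\delta_1,\eps_1,\ldots$ The first two are given by (\ref{plaquette}). The constants $C$ below do not depend on $C_0$. We choose $C_0$ large compared with them, and then $c_0$ small. The bounds already obtained then ensure, at each step, that the next average is defined and that Proposition \ref{noise} and Lemmas \ref{linear} and \ref{poincare} apply. By (\ref{temporal}), they also ensure that the temporal edges between the layers $0$ and $1$ are within $\frac14$ of $1$ in the temporal gauge.

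Let us bound $\eps_k$ for $k\geq1$. Fix $\tau$ and use the temporal gauge. Let $V$ be the holonomy of a temporal plaquette of level $k$, based in the layer $0$, and let $h$ be its temporal edge at the base point. Set $Y=(V-V^{-1})/2i$. Then $\iota V=h^*V^{-1}h$, so that $\iota(Y^m)=-h^*Y^mh$ for odd $m$. By (\ref{path noise}), $Y+n\in\cA$ with $|n|\leq C\nu_k$. Proposition \ref{free SB} and (\ref{powers}) give
$$\|Y^m\|_2\leq\sqrt2\,\Sigma_m(Y,C\nu_k)$$
for odd $m$, and Lemma \ref{catalan} gives $\|Y\|\leq C\nu_k$. We already know that $\|V-1\|\leq C(\delta_{k-1}+\eps_{k-1})\leq1$. Hence $\|V-1\|\leq2\|Y\|$ almost surely, and $\eps_k\leq C\nu_k$.

Let us now bound $\delta_{k+1}$. Let $Y=Y_k$ be defined by (\ref{def Y}), and let $Y'$ be its translate by $e_0$, conjugated by $h_k$. Then $Y'$ is a linear combination of loops of level $k$ and bounded length, based in the layer $0$. By (\ref{path noise}), $Y'+n\in\cA$ with $|n|\leq C\nu_k$. Moreover, $Y\in\cA$. In the temporal gauge, $a=Y'^m-Y^m$ satisfies $\iota a=-h_k^*ah_k$, and $\|Y'^j\|_2=\|Y^j\|_2$ for all $j$. Hence, almost surely,
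$$\|Y'^m-Y^m\|_2\leq\sqrt2\,\Sigma_m(Y,C\nu_k).$$
The powers of $Y$ are limits of linear combinations of loops of the layer $0$. By Theorem \ref{thm fact}, the numbers $\|Y^j\|_2$ are therefore deterministic. For odd $m$, Lemma \ref{poincare} applied to $f=Y^m$ gives
$$\|Y^m\|_2=\|Y^m\|_\E\leq C\,2^{k/2}\,\Sigma_m(Y,C\nu_k).$$
By Lemma \ref{catalan}, $\|Y\|\leq C2^{k/2}\nu_k\leq Cg_k$. Lemma \ref{linear} now gives
$$\delta_{k+1}\leq Cg_k+CC_0^2g_k^2\leq C_0g_{k+1}.$$
This completes the induction. \fin

\section{Wilson loops}

Let $W$ be as in Theorem \ref{thm main}. Passing to a further subsequence, we may assume that it comes from a master field.

We first recall a classical consequence of reflection positivity \cite{Seiler}. By Proposition \ref{RP} for the mirrors $\{x_0=0\}$ and $\{x_0=\frac12\}$, the matrices $(W(R,s+t))_{s,t\geq0}$ and $(W(R,s+t+1))_{s,t\geq0}$ are positive semidefinite. Hence $W(R,\cdot)$ is the sequence of moments of a probability measure on $[0,1]$. It is non-increasing, and $W(R,mT)\geq W(R,T)^m$. Since $W$ is symmetric, it follows that
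\begin{equation}\label{tension}
\sigma\leq-R^{-2}\log W(R,R)\quad\text{for every }R\geq1.
\end{equation}

Theorem \ref{thm block} provides averaged edges which vary slowly in time. The next lemma turns them into a bound for an ordinary square, by folding a loop twice along diagonal mirrors. We write points of the plane $(x_0,x_1)$ as pairs. Let $\Phi\in\cC$ be a unitary supported in $\{x_0=0,\ -R\leq x_1\leq2R\}$. For $t\in\Z$, set
$$\Psi_t=u\big((0,0)\to(t,0)\big)\;\Phi_t\;u\big((t,R)\to(0,R)\big).$$

\begin{lemma}\label{fold}
If $v=\|\Psi_1-\Psi_0\|_\E^2\leq1$, then $W(R,R)\geq e^{-16vR}$.
\end{lemma}

\pf Set $\omega(t)=\langle\Psi_s,\Psi_{s+t}\rangle$, which does not depend on $s$. As in the proof of (\ref{markov}), $\omega$ is the sequence of moments of a probability measure on $[-1,1]$. With $T=2R$, we have
$$\omega(2T)\geq\omega(1)^{2T}=(1-v/2)^{4R}\geq e^{-4vR}.$$

Let $a=u((0,R)\to(R,R))$. The unitary $A=\Psi_{-T}\,a$ is supported in $\{x_0\leq x_1\}$. After cancellation of a backtrack, the unitary $B=\Psi_T\,a$ is supported in $\{x_0\geq x_1\}$. The Cauchy-Schwarz inequality for the form (\ref{RP limit}) gives
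$$\omega(2T)^2=|\langle A,B\rangle|^2\leq\langle\theta A,A\rangle.$$

By cyclicity of the trace, $\langle\theta A,A\rangle=\langle\Psi_{-T}^*\,\theta\Psi_{-T},\,b\rangle$, where $b=a\,(\theta a)^*$ is the holonomy of the corner $(0,R)\to(R,R)\to(R,0)$. This corner lies in $\{x_0+x_1\geq R\}$, whereas the unitary $\Psi_{-T}^*\,\theta\Psi_{-T}$ is supported in $\{x_0+x_1\leq R\}$. Let $\theta'$ be the reflection in $\{x_0+x_1=R\}$. The corner and its image by $\theta'$ form the boundary of the square $[0,R]^2$. A second use of the Cauchy-Schwarz inequality gives
$$\langle\theta A,A\rangle^2\leq\langle\theta'b,b\rangle=W(R,R).$$
Hence $W(R,R)\geq\omega(2T)^4$. \fin

\pfof{Theorem \ref{thm main}} Let $k$ satisfy $g_0+\cdots+g_k\leq c_0$. Let $\Phi$ be the holonomy of $u^{(k)}$ along the segment from $(0,0)$ to $(0,R)$, where $R=m2^k$. Let $h$ and $h'$ be the temporal edges of level $k$ at its two ends, in the temporal gauge. Set $a=h\Psi_1h'^*-\Psi_0$. By (\ref{temporal}) and Theorem \ref{thm block},
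\begin{equation}\label{v bound}
\sqrt v\leq\|a\|_\E+C\sqrt\lambda\sum_{j<k}2^{j(3-d)/2}.
\end{equation}

Assume that $d\geq4$ and take $m=1$. Then $\|a\|\leq\eps_k$, so that $v\leq C\lambda$. By Lemma \ref{fold},
$$W(2^k,2^k)\geq e^{-C\lambda2^k}.$$
If $d\geq5$, then $\sum_{j\geq0}g_j\leq C\sqrt\lambda$, and every $k$ is allowed when $\lambda$ is small. Given $R$ and $T$, choose the least $k$ such that $2^k\geq\max(R,T)$. The first assertion follows from the monotonicity of $W$.

If $d=4$, then $g_j=\sqrt\lambda$, and we may take $k=\lfloor c_0/\sqrt\lambda\rfloor-1$. By (\ref{tension}), $\sigma\leq C\lambda2^{-k}$. This proves the second assertion.

Finally, assume that $d=3$. The largest allowed $k$ satisfies $c/\lambda\leq2^k\leq C/\lambda$, and $\nu_k=C_1\sqrt\lambda$. We take $m=k^2$. The element $h\Psi_1h'^*$ is the holonomy of a self-avoiding path of level $k$ and length $m+2$ with both ends in the layer $0$, and $\iota a=-h^*ah'$. For small $\lambda$, Proposition \ref{free SB} and (\ref{long path}) give $\|a\|_\E\leq Ck\sqrt\lambda$. By (\ref{v bound}), $v\leq C\lambda k^2\leq1$. Lemma \ref{fold} and (\ref{tension}) now give
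$$\sigma\leq\frac{16v}{k^22^k}\leq C\lambda^2.$$
This proves the third assertion. \fin

\end{document}
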